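\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bV}{\overline{\mathcal{V}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{definition}
\newtheorem{rems}{Remarks}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

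\title{A Sharifi map for the even part of the cyclotomic class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sharifi's map relates modular curves to the odd part of the class group of $\Q(\zeta_p)$. We construct a map for the even part, using Siegel cusp forms of genus two and odd weight, and we prove that it is Eisenstein and surjective. It follows that every counterexample to Vandiver's conjecture produces an Eisenstein congruence in level one, and that $K_{4m}(\Z)=0$ for $1\leq m\leq 13$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

Let $p$ be an odd prime, and let $A$ be the class group of $\Q(\zeta_p)$ tensored with $\F_p$. Sharifi's map \cite{Sh1} sends modular symbols to Steinberg symbols of cyclotomic units. Its Eisenstein property is now known, through the work of Fukaya--Kato \cite{FK}, Sharifi--Venkatesh \cite{SV}, Lecouturier--Wang \cite{LW} and Xu (see \cite{Sh2}). The target of the map is the plus part of $K_2$. Since $K_2(\Z[\zeta_p,\frac1p])/p\simeq A\otimes\mu_p$, it sees only $A^-$. It misses $A^+$, whose vanishing is Vandiver's conjecture. In this paper we construct a map onto the missing half. Cyclotomic units are replaced by Eisenstein classes at CM points, and modular symbols by Fourier coefficients of Siegel modular forms.

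Write $A^{(i)}$ for the eigenspace of $A$ for the $i$th power of the mod $p$ cyclotomic character $\omega$. For $n\geq 2$, put
$$\cK_n=H^2(\Z[\tfrac1p],\Z_p(n))\simeq K_{2n-2}(\Z)\otimes\Z_p .$$
This group is finite, and $\cK_n/p\simeq A^{(1-n)}$ (see \cite{Kur}, \cite{Wei}). So $A^+$ corresponds to odd $n$.

Let $S_{j,k}$ be the space of cusp forms for $\mathrm{Sp}_4(\Z)$ of weight $\rho=\det^k\otimes\Sym^j$. We realize $\Sym^j$ on homogeneous polynomials of degree $j$ in $U,V$, with $(g\cdot P)(U,V)=P((U,V)g)$. Fourier coefficients are indexed by the half-integral matrices $T=[t,s,m]=\left(\begin{smallmatrix}t&s/2\\ s/2&m\end{smallmatrix}\right)$, and we write $q^T=q_1^tz^sq_2^m$. Let $S_{j,k}(\Z_p)$ be the lattice of forms with integral coefficients, tensored with $\Z_p$. The Hecke operator $T(\ell)$ has its classical normalization (see (\ref{hecke}) below).

In \S\ref{classes} we attach to each $T>0$ a homogeneous polynomial $c(T)$ of degree $j$ with coefficients in $\cK_n$. It is a sum of cup products of two Eisenstein classes, taken over the pairs of isogenies $x,y:E\to E'$ with Gram matrix $T$.

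\begin{thm}\label{main}
Let $n$ and $k$ be odd integers with $5\leq k<n$, let $j=n-k$, and let $p>n+k$ be a prime. For $\lambda\in\Hom(\cK_n,\F_p)$, put $F_\lambda=\sum_{T>0}\lambda(c(T))\,q^T$.
\begin{enumerate}
\item\label{main1} The series $F_\lambda$ is the reduction modulo $p$ of an element of $S_{j,k}(\Z_p)$.
\item\label{main2} For every prime $\ell\neq p$, we have $T(\ell)F_\lambda=(1+\ell^{k-2})(1+\ell^{n-1})F_\lambda$.
\item\label{main3} If $\lambda\neq0$, then $F_\lambda\neq0$.
\end{enumerate}
Equivalently, sending the $T$th Fourier coefficient to $c(T)$ defines a surjective map
$$\varpi:\Hom(S_{j,k}(\Z_p),\Z_p)\longrightarrow\cK_n/p\simeq A^{(1-n)},$$
and $\varpi$ is annihilated by the operators $T(\ell)-(1+\ell^{k-2})(1+\ell^{n-1})$.
\end{thm}

\begin{rems}
\begin{enumerate}
\item The series $F_\lambda$ is a $K$-theoretic analogue of Kudla's generating series of special cycles \cite{Kud} in signature $(2,2)$, and of the Yoshida lift \cite{Yo}. The proof of (\ref{main2}) adapts Yoshida's commutation relation.
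\item Passing from a symmetric formal series to a Siegel modular form is an idea of Aoki \cite{Ao}, developed over $\mathbf{C}$ by Bruinier--Raum \cite{BR}. We prove the version modulo $p$ that we need.
\item The proof of (\ref{main3}) uses a derivative in the style of Kolyvagin. It also uses supersingular reduction and a theorem of Ihara, as in the work of Cornut \cite{Co} and Vatsal \cite{Va} on Heegner points, and a trace argument of Washington \cite{Wa}.
\item Symbols of elliptic units also occur in \cite{LSSW}, where the imaginary quadratic field is fixed and the source of the map is the homology of a Bianchi space. Here all imaginary quadratic fields occur at once.
\item We do not know whether $\varpi$ is injective on the Eisenstein quotient modulo $p$. We also do not treat higher powers of $p$.
\end{enumerate}
\end{rems}

We deduce an analogue of the Herbrand--Ribet theorem for the even eigenspaces. Let $B_i$ be the $i$th Bernoulli number.

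\begin{thm}\label{HR}
Let $n,k,p$ be as in Theorem \ref{main}.
\begin{enumerate}
\item\label{HR1} If $A^{(1-n)}\neq0$, then there are an eigenform in $S_{n-k,k}$ and a prime $\mathfrak p\mid p$ such that the eigenvalue of $T(\ell)$ is congruent to $(1+\ell^{k-2})(1+\ell^{n-1})$ modulo $\mathfrak p$ for all primes $\ell\neq p$.
\item\label{HR2} The converse holds if $p\nmid B_{k-1}B_{n-k+2}B_{n+k-2}$.
\item\label{HR3} If Vandiver's conjecture fails at a prime $p$, then such a congruence exists with $k=5$ and some odd $n$ with $7\leq n\leq p-6$.
\end{enumerate}
\end{thm}

Siegel cusp forms of odd weight are scarce, and this gives the following application.

\begin{thm}\label{KZ}
We have $K_{4m}(\Z)=0$ for $1\leq m\leq13$. In particular, $A^{(1-n)}=0$ for every odd prime $p$ and every odd $n$ with $3\leq n\leq27$.
\end{thm}

\begin{rems}
\begin{enumerate}
\item Kurihara \cite{Kur} related Vandiver's conjecture to the groups $K_{4m}(\Z)$ and proved that $A^{(-2)}=0$. The cases $m=1$ and $m=2$ of Theorem \ref{KZ} are theorems of Rognes \cite{Ro} and of Dutour Sikiri\'c--Elbaz-Vincent--Kupers--Martinet \cite{DEKM}, which we quote. Soul\'e \cite{So2} proved that $A^{(1-n)}=0$ when $p$ is very large compared with $n$. These works rely on the homology of $\GL_N(\Z)$.
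\item Theorem \ref{HR} (\ref{HR2}) is an application of Ribet's method \cite{Ri}, which Yamauchi \cite{Ya} has used for scalar-valued Siegel forms. The new direction is (\ref{HR1}), which produces a cusp form from an ideal class.
\item We do not prove Vandiver's conjecture. Theorem \ref{KZ} uses its verification for $p<2^{31}$ by Hart--Harvey--Ong \cite{HHO}, and our argument treats all larger primes.
\end{enumerate}
\end{rems}

Section \ref{reminders} collects the facts we need about Galois cohomology and Eisenstein classes. In section \ref{modularity} we define $c(T)$ and prove modularity. Section \ref{proofs} contains the rest of the proof of Theorem \ref{main}, followed by the proofs of Theorems \ref{HR} and \ref{KZ}.

\section{Reminders on Eisenstein classes}\label{reminders}

Until \S\ref{applications}, the integers $n,k,j,p$ are as in Theorem \ref{main}. Thus $p\geq13$, and the automorphism groups in all our moduli stacks have order prime to $p$. Cohomology is continuous \'etale or Galois cohomology. For a prime $\mathfrak l\nmid p$ of a number field $L$, we write $g_{\mathfrak l}:H^0(\cO_L/\mathfrak l,\F_p(n-1))\to H^2(\cO_L[\frac1p],\F_p(n))$ for the Gysin map.

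\begin{lem}\label{galois}
\begin{enumerate}
\item The map $\cK_n\to H^2(\Q,\Z_p(n))$ is injective.
\item If $0<|h|<p-1$, then $H^1(\Q,\Z_p(h))$ is torsion-free. It is zero if moreover $h$ is positive and even.
\item The images of the $g_\ell$, for primes $\ell\equiv-1\pmod{3p}$, generate $\cK_n/p$.
\end{enumerate}
\end{lem}

\begin{proof}
For $h\geq2$ we have $H^1(\Q,\Q_p(h))=H^1(\Z[\frac1p],\Q_p(h))$, and this group vanishes for even $h$ by \cite{So1}. The finite group $\cK_n$ is the cokernel of $H^1(\Q,\Q_p(n))\to H^1(\Z[\frac1p],\Q_p/\Z_p(n))$. Inflation is injective on $H^1$, which gives (i). Part (ii) follows from $H^0(\Q,\F_p(h))=0$.

Under $\cK_n/p\simeq A^{(1-n)}$, the image of $g_\ell$ contains the classes of the primes above $\ell$. Since $n$ is odd, $A^{(1-n)}$ is the Galois group of an unramified $p$-extension of $\Q(\zeta_p)^+$. This extension is linearly disjoint from $\Q(\zeta_{3p})$, so (iii) follows from Chebotarev's theorem.
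\end{proof}

Let $\cY$ be the moduli stack of elliptic curves over $\Z[\frac1p]$, and let $\cT$ be the $p$-adic Tate module of the universal curve, with its Weil pairing $\langle\ ,\ \rangle$. Let $b$ be even with $2\leq b\leq p-5$. The geometric $H^0$ of $\Sym^b\cT/p$ vanishes. Hence $H^1(\cY_{\overline\Q},\Sym^b\cT(1))$ is torsion-free, and its Galois invariants are $H^1(\cY,\Sym^b\cT(1))$. Its Eisenstein line is Galois invariant, as one sees from the residue at the cusp. We let
$$e_b\in H^1(\cY,\Sym^b\cT(1))$$
generate this saturated line. Geometric cohomology is lisse over $\Z[\frac1p]$, so $e_b$ is nonzero modulo $p$ on every geometric fibre. For a prime $\ell\neq p$ we have
\begin{equation}\label{norm}
\sum_{\varphi:E_1\to E}\varphi_*e_b(E_1)=(1+\ell^{b+1})\,e_b(E),
\end{equation}
where the left side is the trace over the isogenies of degree $\ell$ with target $E$.

For the Tate curve over $\Q((q))$, choose a basis $X,Y$ of $\cT$ such that $X$ spans $\Z_p(1)$ and $Y$ lifts $1\in\Z_p$. Let $\kappa_b$ be the class of the extension
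\begin{equation}\label{kappa}
0\to\Sym^b\cT(1)\xrightarrow{\ X\ }\Sym^{b+1}\cT\to\Z_p\to0 .
\end{equation}
The inertia invariants and coinvariants of $\Sym^b\cT$ are generated by $X^b$ and $Y^b$, and the residue of $\kappa_b$ is a unit. Therefore, on the Tate curve,
\begin{equation}\label{cusp}
e_b=\rho_b\kappa_b+\gamma_bX^b,\qquad\rho_b\in\Z_p,\quad\gamma_b\in H^1(\Q,\Z_p(b+1)).
\end{equation}

Now let $\ell\equiv-1\pmod p$ be a prime. A supersingular curve $E$ in characteristic $\ell$ has a model over $\F_{\ell^2}$ whose Frobenius is $-\ell$, and so acts trivially on $E[p]$. Evaluating $e_b(E)$ at Frobenius gives an element $\phi_b(E)\in\Sym^bE[p](1)$.

\begin{lem}\label{ihara}
There is a supersingular curve $E$ with $\phi_b(E)\neq0$.
\end{lem}

\begin{proof}
Let $Y(p)$ be the geometrically connected modular curve of full level $p$ over $\F_{\ell^2}$. Its supersingular points are rational. On $Y(p)$, the class $e_b$ modulo $p$ defines an \'etale cover with group $\Sym^b\F_p^2$. If $u$ generates the tame inertia at the cusp of $\cY$, then $e_b(u^p)=(u-1)^{p-1}e_b(u)=0$. So the cover extends to an \'etale cover of $X(p)$.

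Ihara \cite{Ih} proved that a finite \'etale cover of $X(p)$ in which all supersingular points split completely is trivial. If $\phi_b$ were identically zero, the geometric class of $e_b$ modulo $p$ would therefore come from $H^1(\SL_2(\F_p),\Sym^b\F_p^2)$. This group vanishes: the torus acts on the $H^1$ of the unipotent subgroup by $t^{-b-2}$, and $0<b+2<p-1$. This is a contradiction.
\end{proof}

\section{From CM points to Siegel modular forms}\label{modularity}

\subsection{The classes $c(T)$}\label{classes}
Put
$$r=k-2,\qquad a=j+2r=n+k-4 .$$
Then $a$ and $j$ are even, $2\leq j<a\leq p-5$, and $r+j=n-2$. For $T=[t,s,m]>0$, let $Z(T)$ be the stack over $\Q$ of quadruples $(E,E',x,y)$, where $x,y\in\Hom(E,E')$ satisfy $\deg(Ux+Vy)=tU^2+sUV+mV^2$. It is reduced and has finitely many geometric points, all with complex multiplication. For $v$ and $w$ in the Tate modules $\cT$ and $\cT'$ of $E$ and $E'$, put
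$$P_{x,y}(v,w)=\langle xv,yv\rangle^r\,\langle(Ux+Vy)v,w\rangle^j\in\Z_p(n-2)[U,V].$$
This has bidegree $(a,j)$ in $(v,w)$. As $a<p$, it defines a linear map on $\Sym^a\cT\otimes\Sym^j\cT'$ by $v^a\otimes w^j\mapsto P_{x,y}(v,w)$. We set
$$c(T)=\Tr_{Z(T)/\Q}\,P_{x,y}\bigl(e_a(E)\cup e_j(E')\bigr).$$
To compute the trace, add full level $12$ structures to both curves, take the corestriction, and divide by the $p$-adic unit $|\GL_2(\Z/12)|^2$. The curves then have good reduction everywhere, so the coefficients of $c(T)$ lie in $\cK_n$.

Applying a matrix $g$ to the column $(x,y)$ replaces $T$ by $gTg^t$ and $P_{x,y}$ by $(\det g)^r\,g\cdot P_{x,y}$. Hence
\begin{equation}\label{sym}
c(gTg^t)=\rho(g)\,c(T)\qquad\text{for }g\in\GL_2(\Z).
\end{equation}
For $r\leq i\leq r+j$, let $P^i_{x,y}$ and $c_i(T)$ be the coefficients of $U^{i-r}V^{j-i+r}$ in $P_{x,y}$ and $c(T)$. Note that $P^i_{x,y}$ has degree $i$ in $x$ and degree $a-i\geq r$ in $y$.

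\subsection{The contribution of the cusps}
Fix such an $i$ and an integer $m\geq1$. Let $C$ be the stack over $\Q$ of isogenies $y:E\to E'$ of degree $m$ which are not divisible by $p$. On $C$, put
$$\cV=\Hom(\Sym^i\cT,\Sym^i\cT'),\qquad\bV=\cV/\Z_p\cdot\Sym^iy,\qquad W=\Sym^a\cT\otimes\Sym^j\cT'(2).$$
The sheaf $\bV$ is torsion-free. The expression $P^i_{x,y}$ is linear in $\Sym^ix$ and vanishes at $x=y$, so it defines a map $\Pi:W\to\bV^\vee(n)$. For $h\in H^2_c(C,\bV(1))$, put
$$I(h)=\Tr_{C/\Q}\bigl(h\cup\Pi(e_a(E)\cup e_j(E'))\bigr)\in H^2(\Q,\Z_p(n)).$$

\begin{lem}\label{boundary}
If $h$ maps to $0$ in $H^2(C,\bV(1))$, then $I(h)\in p\cK_n$.
\end{lem}

\begin{proof}
At a cusp, $E$ and $E'$ are Tate curves with parameters $q$ and $q'$, where $q'^{d'}=q^d$ and $dd'=m$, and $y$ is induced by the $d$th power map. Let $g=\gcd(d,d')$, and let $L$ be generated by the $g$th root of unity $\eta=q'^{d'/g}q^{-d/g}$. The field $\Q((q))(q')$ is of the form $L((q_0))$, where $q=q_0^{d'/g}$ and $q'=q_0^{d/g}$ up to powers of $\eta$. Its Galois group is $\cG=\widehat\Z(1)\rtimes G_L$.

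The class $h$ is a sum of boundaries of classes $\xi\in H^1(\cG,\bV(1))$. So it suffices to show that
$$\Cor_{L/\Q}\,\mathrm{res}\bigl(\xi\cup\Pi(e_a\cup e_j)\bigr)\in p\cK_n .$$
By (\ref{cusp}), we have
$$e_a\cup e_j=e_a\cup\gamma_jX^j+\rho_j\,\gamma_aX^a\cup\kappa_j+\rho_a\rho_j\,\kappa_a\cup\kappa_j .$$

\emph{The first term.} By the projection formula, it contributes the product of $\gamma_j$ with an element of $H^1(\Q,\Z_p(k-1))$. This group is zero because $k$ is odd (Lemma \ref{galois}).

\emph{The second term.} It contributes the product of $\gamma_a$ with an element of the torsion-free group $H^1(\Q,\Z_p(3-k))$. It is thus enough to see that $X^a\otimes\kappa_j$ is torsion. After inverting $p$, we identify $\cT'$ with $\cT$. The class then comes from the $H^1$ of the algebraic group $\mathbf G_a\rtimes\mathbf G_m$ through which $\cG$ acts, with coefficients in
$$\Sym^a\cT\otimes\Sym^j\cT(1-a)=\bigoplus_{l=0}^j\Sym^{a+j-2l}\cT(l+1-a).$$
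The $H^1$ of $\mathbf G_a$ is $\bigoplus_l\Q_p(l-a)$. It has no $\mathbf G_m$-invariants because $j<a$.

\emph{The third term, when $p\nmid g$.} Here $\kappa_a\cup\kappa_j$ is pulled back from
$$H^2(\Z_p(1)\rtimes\Z_p^\times,W)=H^1(\Z_p^\times,W_{\Z_p(1)}(-1)).$$
One of $d'/g$ and $d/g$ is prime to $p$, so one of $\Sym^a\cT$ and $\Sym^j\cT'$ is generated under inertia by a power of $Y$. The coinvariants are therefore generated by $Y^a\otimes\Sym^j\cT'$ or by $\Sym^a\cT\otimes Y^j$. So $\mu_{p-1}\subset\Z_p^\times$ acts on $W_{\Z_p(1)}(-1)$ through characters $\omega^l$ with $1\leq l\leq a+1<p-1$, and the displayed group vanishes.

\emph{The third term, when $p\mid g$.} Let $\cG_p=\Z_p(1)\rtimes G_{L,p}$, where $G_{L,p}$ is the Galois group of the maximal extension unramified outside $p\infty$. All our modules, and the extensions (\ref{kappa}), come from $\cG_p$. Modulo $p$, the nonzero map $y$ kills $X$ and has image $\mu_p$. Hence $\mu_p\subset L$, and we may assume that $yY\equiv X$. Identify $\cV^\vee/p$ with $\Sym^i\cT\otimes\Sym^i\cT'/p$ by the Weil pairing. The formula for $P_{x,y}$ shows that, up to a scalar,
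$$\Pi\equiv\partial_Y^{\,a-i}\otimes X^r\partial_Y^{\,j-i+r}\pmod p .$$
The second factor takes values in $X\Sym^{i-1}\cT'/p$. Since $r\geq2$, it extends along (\ref{kappa}) to the equivariant map $X^{r-1}\partial_Y^{\,j-i+r}$ with the same target, and so it kills $\kappa_j$. Moreover $\Sym^i\cT\otimes X\Sym^{i-1}\cT'/p$ is contained in $\bV^\vee/p$. We conclude that $\Pi(\kappa_a\cup\kappa_j)=p\tau$ for some $\tau\in H^2(\cG_p,\bV^\vee(n))$.

It remains to check that $\xi$ comes from $\cG_p$, for then $\Cor_{L/\Q}\mathrm{res}(\xi\cup\tau)\in\cK_n$. The inertia group of a prime $\mathfrak q\nmid p$ of $L$ commutes with $\Z_p(1)$. The restriction of $\xi$ to it is therefore given by an element of $\bV$ fixed by $\Z_p(1)$ and by the Frobenius at $\mathfrak q$. The $\Z_p(1)$-invariants of $\bV\otimes\Q_p$ are $\bigoplus_{l=1}^i\Q_p(l)$, so this element is zero.
\end{proof}

\subsection{Modularity in one variable}

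\begin{prop}\label{rows}
Let $\zeta\in\overline\Q_p$ be a root of unity whose order $M\geq3$ is a power of $2$ or of $3$. Then $\sum_{t,s}\lambda(c_i[t,s,m])\,\zeta^sq_1^t$ is the reduction of a cusp form of weight $i+2$ for $\Gamma_1(M')$, for some power $M'$ of $M$.
\end{prop}

\begin{proof}
Let $\cO=\Z_p[\zeta]$, with trivial Galois action. On $\cY_\Q^2$, let $\mathcal M$ be the sheaf of free $\cO$-modules with basis $\Hom(E[M],E'[M])$. The stack $Z(t)$ of isogenies $x$ of degree $t$ carries the section $\Sym^ix\otimes[x]$. Its cycle class is an element
$$\theta_t\in H^2(\cY_\Q^2,\cV\otimes\mathcal M(1)).$$
The sheaf $\cV$ is geometrically the local system of harmonic tensors of degree $i$ for the even unimodular lattice $(M_2(\Z),\det)$, and $\Sym^ix$ is the harmonic projection of $x^{\otimes i}$. By \cite[Theorem 1.1]{FM}, in signature $(2,2)$ and genus one, the image of $\sum_t\theta_tq_1^t$ in the complex cohomology of $\Gamma(M)^2$ is a cusp form of weight $i+2$. Its level is $\Gamma_1(M')$ for some power $M'$ of $M$.

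Since $0<i<p$, the module $\Sym^i\cT/p$ has no $\Gamma(M)$-invariants. By the K\"unneth formula, the cohomology of $\Gamma(M)^2$ with coefficients in $\cV\otimes\mathcal M$ vanishes in degrees $0$ and $1$ and is torsion-free in degree $2$. By the Hochschild--Serre spectral sequence, $H^2(\cY_\Q^2,\cV\otimes\mathcal M(1))$ injects into the latter group. So if $(b_t)$ is a finitely supported sequence of integers annihilating the coefficients of every form in $S_{i+2}(\Gamma_1(M'))$, then $\sum b_t\theta_t=0$.

Pull this relation back to $C$. Then apply the projection $\cV\to\bV$ and the map $\mathcal M\to\cO$ given by $[x]\mapsto\zeta^{\mathrm{tr}(y^\vee x)}$. On the one-dimensional components of the fibre product of $Z(t)$ and $C$ we have $x\in\Z_{(p)}y$, so they contribute nothing. The other components are transversal intersections. They form the part of $\coprod_sZ([t,s,m])$ where $p\nmid y$. Let $h\in H^2_c(C,\bV(1))\otimes\cO$ be the sum of their classes with coefficients $b_t\zeta^s\Sym^ix$. We have shown that $h$ vanishes in $H^2(C,\bV(1))\otimes\cO$.

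The points where $p\mid y$ contribute multiples of $p$ to $c_i(T)$. By Lemmas \ref{boundary} and \ref{galois} (i), we obtain
$$\sum_{t,s}b_t\,\zeta^sc_i[t,s,m]\equiv I(h)\equiv0\pmod{p\cK_n\otimes\cO}.$$
The sequences $(b_t)$ form a saturated subgroup of $\bigoplus_t\Z$, and the quotient is dual to the lattice of integral cusp forms. The proposition follows.
\end{proof}

\subsection{Formal Siegel modular forms}
In this subsection, $k$ temporarily denotes any integer and $j$ any even integer with $0\leq j<p$. We say that a series $F=\sum_{T\geq0}f(T)q^T$ over $\overline\F_p$ is a \emph{formal form} of weight $(j,k)$ if it satisfies (\ref{sym}) and the following condition. For every $\zeta$ as in Proposition \ref{rows}, the coefficient of $U^lV^{j-l}q_2^m$ in $F|_{z=\zeta}$ is the reduction of a modular form of weight $k+l$ for $\Gamma_1(M')$, with $M'$ a power of $M$.

The reduction of a classical Siegel form is a formal form: translate it by a rational unipotent matrix and restrict to the diagonal. The invariant pairing on $\Sym^j$ is perfect modulo $p$. It sends formal forms $F$ and $G$ of weights $(j,k)$ and $(j,k')$ to a formal form $(F,G)$ of weight $(0,j+k+k')$.

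\begin{prop}\label{formal}
Every formal form is the $q$-expansion of a section of the automorphic bundle of the same weight on the moduli stack $\mathcal A_2$ of principally polarized abelian surfaces over $\overline\F_p$.
\end{prop}

\begin{proof}
We use freely the irreducibility of $\mathcal A_2$ and the $q$-expansion principle \cite{FC}.

\emph{Assume first that $j=0$ and $k$ is even.} Let $\Phi q_2^m$ be the first nonzero term of $F$ as a series in $q_2$. By (\ref{sym}), $\Phi$ is divisible by $q_1^m$, is invariant under $z\mapsto z^{-1}$, and satisfies the elliptic transformation law of index $m$. That law forces its lowest coefficient in $q_1$ to have degree at most $m$ in $z+z^{-1}$. Let
$$\phi_{-2}=z-2+z^{-1}+O(q_1),\qquad\phi_0=z+10+z^{-1}+O(q_1)$$
be the weak Jacobi forms of index $1$ and weights $-2$ and $0$ \cite[\S9]{EZ}. Removing lowest coefficients one at a time, we get
$$\Phi=\sum_{l=0}^mf_l\,\phi_{-2}^l\,\phi_0^{m-l},\qquad f_l\in q_1^m\overline\F_p[[q_1]].$$

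Evaluate this at $m+1$ roots of unity of $2$-power order at least $4$, no two of them equal or inverse. The quotient $\phi_0/\phi_{-2}$ is a multiple of $\wp$. So the determinant of the resulting Vandermonde system is, up to a constant, a product of values of $\phi_{-2}$ and of differences of values of $\wp$. It has no zero on the upper half plane, and its constant term is a $p$-adic unit. Hence $f_l$ is a weakly holomorphic form modulo $p$ of weight $k+2l$ for some $\Gamma_1(2^N)$. The same holds for some $\Gamma_1(3^N)$, and these two groups generate $\SL_2(\Z)$. It follows that $f_l=\Delta^mg_l(E_4,E_6)$ for a polynomial $g_l$ of weight $k+2l-12m$.

Igusa's forms $\mathcal E_4,\mathcal E_6,\chi_{10},\chi_{12}$ have integral coefficients \cite{Ig}. Their first terms are $E_4$, $E_6$, $\Delta\phi_{-2}q_2$ and $\Delta\phi_0q_2$. Subtracting $\sum_lg_l(\mathcal E_4,\mathcal E_6)\chi_{10}^l\chi_{12}^{m-l}$ from $F$ increases $m$. All the $g_l$ vanish once $10m>k$, so $F$ is a polynomial in Igusa's forms.

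\emph{Assume next that $j=0$ and $k$ is odd.} Take a form of odd weight which is nonzero modulo $p$, such as $\chi_{35}$. The first case applied to $\chi_{35}F$ shows that $F$ is a meromorphic form. Applied to $F^2$, it shows that $F$ has no poles.

\emph{Finally, let $j$ be arbitrary.} We claim that the reductions of classical forms $G$ of weights $(j,k')$, with $k'$ varying, generate $\Sym^j$ of the Hodge bundle in codimension one. An automorphism of a general point of a divisor fixes a hyperplane in the tangent space, which is dual to $\Sym^2$ of the Hodge bundle. So the automorphism group is generated by $-1$ and at most one involution with eigenvalues $1,-1$ on the Hodge bundle. The determinant of that bundle is ample and the stack is tame over $\Z_p$. For large $k'$, the forms $G$ therefore span the invariant part of the fibre at such a point. The involution has determinant $-1$, so the two parities of $k'$ give the whole fibre. This proves the claim.

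Each $(F,G)$ is a regular scalar form by the first two cases. Using $j+1$ generically independent forms $G$, we see that $F$ is the expansion of a meromorphic section. By the claim, it has no poles.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

The following lemma will produce classes of prime ideals from cup products.

Let $L'/L$ be a cyclic extension of number fields of degree $p$. Let $\sigma$ generate its Galois group, and let $\chi\in H^1(L,\F_p)$ be the character with $\chi(\sigma)=1$. Let $\Sigma$ be the set of ramified primes not above $p$. For $\mathfrak l\in\Sigma$, the residue field $\F_{\mathfrak l}$ contains $\mu_p$, and the residue $\partial_{\mathfrak l}\chi\in\F_p(-1)$ is nonzero.

\begin{lem}\label{derivative}
Let $h,h'>0$ with $h+h'=n$. Let $\beta\in H^1(\cO_{L'}[\frac1p],\Z_p(h))$ and $\beta'\in H^1(\cO_{L'}[\frac1p],\Z_p(h'))$ have trivial corestriction to $L$. For $\mathfrak l\in\Sigma$, the restriction of $\beta$ to $\F_{\mathfrak l}$ is the Bockstein of a unique $\alpha_{\mathfrak l}\in H^0(\F_{\mathfrak l},\F_p(h))$, and likewise $\beta'$ gives $\alpha'_{\mathfrak l}$. In $H^2(\cO_L[\frac1p],\F_p(n))$, we have
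$$\sum_{l\in\F_p}l\,\Cor_{L'/L}(\beta\cup\sigma^l\beta')=\pm\sum_{\mathfrak l\in\Sigma}g_{\mathfrak l}(\alpha_{\mathfrak l}\,\alpha'_{\mathfrak l}\,\partial_{\mathfrak l}\chi).$$
\end{lem}

\begin{proof}
Let $\pi:\Spec\cO_{L'}[\frac1p]\to S=\Spec\cO_L[\frac1p]$ be the covering, and let $\iota$ be the inclusion of $S\setminus\Sigma$ in $S$. The image $\mathcal I$ of the trace $\pi_*\Z_p\to\Z_p$ fits in an exact sequence of sheaves
$$0\to\mathcal I\to\Z_p\to\bigoplus_{\mathfrak l\in\Sigma}\F_p\to0 .$$
By hypothesis, the trace of $\beta$ in $H^1(S,\mathcal I(h))$ is the boundary of some $(\alpha_{\mathfrak l})$. At $\mathfrak l$, the trace is multiplication by $p$, so $\beta$ restricts to the Bockstein of $\alpha_{\mathfrak l}$. Uniqueness holds because $H^0(\F_{\mathfrak l},\Z_p(h))=0$. The trace of $\beta$ in $H^1(S,\iota_!\F_p(h))$ is then also the boundary of $(\alpha_{\mathfrak l})$.

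Let $N=\F_p[\sigma]/(\sigma-1)^2$, viewed as a local system on $S\setminus\Sigma$, with the alternating pairing $(\sigma^l,\sigma^{l'})=l'-l$. The norm element is zero in $N$, so there is a map $\pi_*\Z_p\to\iota_!N$. Up to sign, the left side of the formula is the cup product of the images of $\beta$ and $\beta'$ under this map.

The image of $\beta$ is represented by a cocycle $\gamma$ on $S\setminus\Sigma$ together with elements $b_{\mathfrak l}\in N(h)$ such that $\gamma=db_{\mathfrak l}$ on the decomposition group at $\mathfrak l$. By the first paragraph, we may assume that $\gamma$ takes values in $(\sigma-1)N(h)$ and that $b_{\mathfrak l}$ has augmentation $\pm\alpha_{\mathfrak l}$, with a sign independent of $\mathfrak l$. Do the same for $\beta'$. Then $\gamma\cup\gamma'=0$, so the cup product is the boundary of the local classes
$$b_{\mathfrak l}\cup db'_{\mathfrak l}=\pm\alpha_{\mathfrak l}\alpha'_{\mathfrak l}\chi\in H^1(L_{\mathfrak l},\F_p(n)).$$
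In $H^2(S,\F_p(n))$, this boundary is the sum of the Gysin images of their residues.
\end{proof}

\subsection{Modularity and the Eisenstein property}
By (\ref{sym}) and Proposition \ref{rows}, $F_\lambda$ is a formal form of weight $(j,k)$. It is supported on $T>0$, so by Proposition \ref{formal} it is a cusp form over $\F_p$. Since $k\geq5$ and $p>n+k$, the higher cohomology of the sheaf of cusp forms of this weight on a toroidal compactification of level $3$ vanishes modulo $p$. This is a theorem of Lan--Suh \cite{LS}; see \cite[Theorem 5.1]{CG} for the statement in genus two. Hence $F_\lambda$ lifts to $\Z_p$ in level $3$. Averaging over $\mathrm{GSp}_4(\F_3)$, whose order is prime to $p$, proves Theorem \ref{main} (\ref{main1}).

The $T$th coefficient of $T(\ell)\sum c(T)q^T$ is
\begin{equation}\label{hecke}
c(\ell T)+\ell^{2k+j-2}\sum_D\rho(D)^{-1}c(DTD^t/\ell)+\ell^{2k+j-3}c(T/\ell),
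\end{equation}
where $D$ runs through the integral matrices of determinant $\ell$ modulo $\SL_2(\Z)$ on the left. The matrix $\ell D^{-1}$ identifies $Z(DTD^t/\ell)$ with the part of $Z(\ell T)$ where $D$ kills the column $(x,y)$ modulo $\ell$. Likewise, multiplication by $\ell$ identifies $Z(T/\ell)$ with the part where $x\equiv y\equiv0$. Under these maps $P_{x,y}$ is multiplied by $\ell^{2k+j-2}\rho(D)^{-1}$ and by $\ell^{2k+j-4}$. So (\ref{hecke}) is the trace defining $c(\ell T)$, where a point has multiplicity $1$, $2$ or $2\ell+2$ according as the span of $x,y$ in $\Hom(E[\ell],E'[\ell])$ has dimension $2$, $1$ or $0$.

This span consists of singular matrices. A plane of singular $2\times2$ matrices has either a common kernel or a common image, and not both. The multiplicity is therefore the number of lines in $E[\ell]$ killed by $x$ and $y$, plus the number of lines in $E'[\ell]$ killed by $x^\vee$ and $y^\vee$.

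A line of the first kind gives $(x,y)=(x_1\varphi,y_1\varphi)$, where $\deg\varphi=\ell$ and $(x_1,y_1)\in Z(T)$. In that case $P_{x,y}(v,w)=P_{x_1,y_1}(\varphi v,w)$. A line of the second kind gives $(x,y)=(\varphi^\vee x_1,\varphi^\vee y_1)$, and $P_{x,y}(v,w)=\ell^rP_{x_1,y_1}(v,\varphi w)$. By (\ref{norm}), the sum (\ref{hecke}) equals
$$\bigl(1+\ell^{a+1}+\ell^r(1+\ell^{j+1})\bigr)c(T)=(1+\ell^{k-2})(1+\ell^{n-1})\,c(T).$$
This proves Theorem \ref{main} (\ref{main2}).

\subsection{Surjectivity}
Suppose that $F_\lambda=0$, and fix a prime $\ell\equiv-1\pmod{3p}$. By Lemma \ref{galois} (iii), it suffices to prove that $\lambda\circ g_\ell=0$.

Let $\delta=\sqrt{-3}$ and $K=\Q(\delta)$. For $f>1$ prime to $p$, let $\cO_f$ be the order of conductor $f$ in $K$, and let $H_f$ be its ring class field. The stack of elliptic curves $E$ with an isomorphism $\cO_f\simeq\End(E)$ has coarse space $\Spec H_f$. Put $Q(v)=\langle v,\delta v\rangle$. For $b\in\{a,j\}$, applying $Q^{b/2}$ to $e_b(E)$ gives a class
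$$\epsilon_{b,f}\in H^1(\cO_{H_f}[\tfrac1p],\Z_p(b/2+1)).$$

\emph{Step 1. For all $\tau\in\Gal(H_f/K)$, we have}
\begin{equation}\label{killed}
\lambda\bigl(\Cor_{H_f/\Q}(\epsilon_{a,f}\cup\tau\epsilon_{j,f})\bigr)=0 .
\end{equation}
Let $c^*(T)$ be the part of $c(T)$ where $(x,y)$ is a basis of $\Hom(E,E')$. Then $c(T)-c^*(T)$ is a sum of terms $(\det g)^r\,g\cdot c^*(T')$, with $g$ integral and $\det T'<\det T$. By induction, $\lambda$ kills every $c^*(T)$.

Let $T$ be primitive of discriminant $-3f^2$. The points defining $c^*(T)$ are the curves $E$ with $\End(E)\simeq\cO_f$, where $f\delta=x^\vee y-y^\vee x$. The curve $E'$ is the twist of $E$ by the ideal class attached to $T$. It is thus the conjugate of $E$ by an element $\tau$, and every $\tau$ occurs. Apply $(m\partial_U^2-s\partial_U\partial_V+t\partial_V^2)^{j/2}$ to $P_{x,y}$. We get
$$j!\,\langle xv,yv\rangle^r\det\bigl(\langle xv,w\rangle y-\langle yv,w\rangle x\bigr)^{j/2}=\pm\,j!\,\langle xv,yv\rangle^{a/2}\langle x^\vee w,y^\vee w\rangle^{j/2}.$$
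This is a unit times $Q(v)^{a/2}Q(w)^{j/2}$, which proves (\ref{killed}).

\emph{Step 2. The derivative at $\ell$.} Take $f=3^{N+1}$, and put $L=H_f$. The group $G=\Gal(L/K)$ has order $3^N$. The prime $\ell$ is inert in $K$, and $\ell\cO_K$ splits completely in $L$. All primes $\mathfrak l\mid\ell$ of $L$ have residue field $\cO_K/\ell$. The extension $H_{f\ell}/L$ is cyclic of degree $\ell+1$ and totally ramified at these primes. Its subextension $L'$ of degree $p$ is unramified elsewhere, and its character $\chi$ comes from $K$. Put
$$\beta_b=\ell^{b/2}\Cor_{H_{f\ell}/L'}\epsilon_{b,f\ell}-\frac{1+\ell^{b+1}}{p}\,\epsilon_{b,f}.$$
If $E$ has conductor $f$, the $\ell+1$ curves $E_1$ in (\ref{norm}) have conductor $f\ell$ and are conjugate over $L$. Since $Q(\varphi v)=\ell Q(v)$, equation (\ref{norm}) gives $\Cor_{L'/L}\beta_b=0$.

At a prime above $\ell$ these curves are supersingular, so $\varphi^\vee:E\to E_1$ reduces to the relative Frobenius. The Frobenius automorphism of $\overline\F_\ell$ induces $\varphi^\vee$ on Tate modules and acts by $\ell$ on $\Z_p(1)$. By transport of structure, $e_b(E_1)=\ell\,\varphi^\vee_*e_b(E)$ over the residue field, and so $\varphi_*e_b(E_1)=\ell^{b+1}e_b(E)$ there. Hence $\beta_b$ restricts at $\mathfrak l$ to
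$$\frac{(\ell+1)\ell^{b+1}-1-\ell^{b+1}}{p}\,\epsilon_{b,f}=\frac{\ell^{b+2}-1}{p}\,\epsilon_{b,f}.$$
This is the Bockstein of $\psi_b(\mathfrak l):=\epsilon_{b,f}(\mathrm{Frob}_{\mathfrak l})\in\F_p(b/2+1)$.

For $\tau\in G$, lifted to $L'$, apply Lemma \ref{derivative} to $\beta_a$ and $\tau\beta_j$, and take the corestriction to $\Q$. The terms coming from $L$ drop out of the left side, because $\sum_ll=0$. By (\ref{killed}) for the conductor $f\ell$, the left side is then killed by $\lambda$. On the right side, $\partial_{\mathfrak l}\chi$ does not depend on $\mathfrak l$. The corestriction from $\F_{\ell^2}$ to $\F_\ell$ on $\F_p(n-1)$ is multiplication by $1+\ell^{n-1}$, which is $2$ because $n$ is odd. We conclude that $\lambda\circ g_\ell=0$, provided that
\begin{equation}\label{conv}
\sum_{\mathfrak l\mid\ell}\psi_a(\mathfrak l)\,\psi_j(\tau^{-1}\mathfrak l)\neq0
\end{equation}
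for some $N$ and some $\tau\in G$.

\emph{Step 3. Proof of (\ref{conv}).} Fix a prime of $\overline\Q$ above $\ell$ and a generator of $\mu_p$, and view $\psi_b$ as a function $G\to\F_p$. We show that, for large even $N$, its Fourier coefficient at every faithful character $G\to\overline\F_p^\times$ is nonzero. This implies (\ref{conv}), since the left side of (\ref{conv}) is a convolution.

Let $\theta=3\delta$. The order $\cO_3$ has class number one. Let $E$ have endomorphism ring $\cO_3$, and identify its $3$-adic Tate module with $\Lambda=\Z_3[\theta]$. The group $G=\Lambda^\times/\Z_3[3^N\theta]^\times$ is cyclic. It is represented by the $1+x\theta$ with $x\in\Z/3^N$, and its group law is $(x+x')/(1-27xx')$. In the basis $(1,\theta)$, put
$$u(x)=\begin{pmatrix}1&0\\ x&1\end{pmatrix},\qquad d_N=\begin{pmatrix}3^{-N/2}&0\\ 0&3^{N/2}\end{pmatrix}.$$
For $g\in\SL_2(\Q_3)$, let $E_g$ be the curve isogenous to $E$ which corresponds to the lattice $g\Lambda$. Then $E_g[p]=E[p]$. The curves of conductor $f$ are the $E_g$ with $g=u(x)d_N$. Write a bar for reduction above $\ell$, and put
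$$\Psi(g)=Q^{b/2}\bigl(\phi_b(\overline E_g)\bigr).$$
Up to a translation and an inversion of $G$, the function $\psi_b$ is $x\mapsto\Psi(u(x)d_N)$.

Let $\Gamma$ be the group of elements of norm one in $\End(\overline E)[\frac13]$. It is a cocompact lattice in $\SL_2(\Q_3)$, and $\phi_b(\overline E_{\gamma g})=\gamma\phi_b(\overline E_g)$ for $\gamma\in\Gamma$. So $\Psi$ is left invariant under the congruence subgroup $\Gamma(p)$. By strong approximation, $\Gamma$ surjects onto $\SL(E[p])$, and every supersingular curve is some $\overline E_g$. Since $\Sym^bE[p]$ is irreducible and nontrivial, Lemma \ref{ihara} shows that \emph{$\Psi$ is not constant}.

Let $3^\nu$ be the exact power of $3$ dividing the order of $\F_p(\mu_3)^\times$. For a primitive $3^\nu$th root of unity $\zeta$, put
$$\Psi_\zeta(g)=\sum_{l\bmod3^\nu}\zeta^l\,\Psi\bigl(g\,u(l/3^\nu)\bigr).$$
We claim that $\Psi_\zeta\neq0$. Otherwise, translating on the right by diagonal matrices of $\SL_2(\Z_3)$ gives $\Psi_{\zeta^c}=0$ for all $c\equiv1\pmod3$. Summing over these $c$, we get $\sum_{l\bmod3}\zeta_3^l\Psi(gu(l/3))=0$ for all $g$, with $\zeta_3$ a primitive cube root of unity. The lattices $gu(l/3)\Lambda$ are three of the four neighbours of a vertex of the Bruhat--Tits tree. Its stabilizer permutes the neighbours through the alternating group, under which $(1,\zeta_3,\zeta_3^2,0)$ generates all vectors of sum zero. So $\Psi$ takes one value on the four neighbours. As the tree is connected, $\Psi$ is constant, which is a contradiction.

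Suppose now that $\sum_{\tau}\xi(\tau)\psi_b(\tau)=0$ for a faithful character $\xi$, with $N\geq2\nu$. Multiply by $\xi(\tau_0)^{-1}$, for $\tau_0\in G$, and take the trace to $\F_p(\mu_3)$. Roots of unity of $3$-power order greater than $3^\nu$ have trace zero, so $\sum_{\tau\in G[3^\nu]}\xi(\tau)\psi_b(\tau_0\tau)=0$. Taking $\tau_0=1+x\theta$ with $x\in3^\nu\Z_3$, and using $u(3^{N-\nu}l)d_N=d_Nu(l/3^\nu)$, we find a $\zeta$ such that
$$\Psi_\zeta(u(x)d_N)=0\qquad\text{for all }x\in3^\nu\Z_3 .$$
Fix a principal congruence subgroup $J\subset\SL_2(\Z_3)$, of level divisible by $3^\nu$, under which every $\Psi_\zeta$ is right invariant. An element of $J$ has the form $u(x)g'$ with $x\in3^\nu\Z_3$ and $g'\in J$ upper triangular, and then $d_N^{-1}g'd_N\in J$. Hence $\Psi_\zeta$ vanishes on $Jd_N$.

By the Howe--Moore theorem, the action of $\SL_2(\Q_3)$ on $\Gamma(p)\backslash\SL_2(\Q_3)$ is mixing. So for large $N$ the set $Jd_N$ meets the support of each of the finitely many nonzero functions $\Psi_\zeta$. No such $\xi$ exists for these $N$. This proves (\ref{conv}), and with it Theorem \ref{main}.

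\subsection{Proofs of Theorems \ref{HR} and \ref{KZ}}\label{applications}
We use Hecke's trivial bound. An eigenvalue $\mu_\ell$ of $T(\ell)$ on $S_{n-k,k}$ satisfies
\begin{equation}\label{bound}
|\mu_\ell|\leq\ell^{(n+k)/2-3}(1+\ell)(1+\ell^2).
\end{equation}

Theorem \ref{HR} (\ref{HR1}) follows from Theorem \ref{main} and the Deligne--Serre lifting lemma. For (\ref{HR3}), note that $A^+$ is the sum of the $A^{(1-n)}$ with $n$ odd and $3\leq n\leq p-2$. Those with $n=3,5$ vanish by \cite{Kur} and \cite{DEKM}. Those with $n=p-2,p-4$ vanish by the reflection theorem and Herbrand's theorem, since $B_2$ and $B_4$ have numerator $\pm1$. The others are covered by (\ref{HR1}) with $k=5$.

We now prove (\ref{HR2}). An eigenform in $S_{n-k,k}$ has a semisimple four-dimensional $\mathfrak p$-adic Galois representation, unramified outside $p$, whose Frobenius traces are the $\mu_\ell$. It is crystalline at $p$ with Hodge--Tate weights $0$, $k-2$, $n-1$ and $n+k-3$ (see \cite{Wes} and \cite{FC}). Under the congruence, the constituents of its reduction are the four distinct characters $\omega^h$, where $h$ runs through these weights.

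If the representation were a sum of characters, the congruence would be an equality, contrary to (\ref{bound}). So it has an irreducible constituent of dimension at least two. Let $h$ be the least weight such that $\omega^h$ occurs in the reduction of this constituent. The reduction is multiplicity free, so there is a stable lattice whose reduction has socle $\omega^h$. That reduction contains a nonsplit extension of some $\omega^{h'}$ by $\omega^h$, with $h'>h$. As the weights lie in $[0,p-2]$, Fontaine--Laffaille theory shows that the extension splits at $p$. Hence $A^{(h-h')}\neq0$. The possible values of $h'-h$ are $k-2$, $n-k+1$, $n+k-3$ and $n-1$. Herbrand's theorem and our hypothesis exclude the first three. This proves Theorem \ref{HR}.

Finally, we prove Theorem \ref{KZ}. By \cite{Ro} and \cite{DEKM}, we may assume that $n=2m+1$ satisfies $7\leq n\leq27$. The group $K_{4m}(\Z)$ is finite of odd order \cite{Wei}. If a prime $p$ divides its order, then $A^{(1-n)}\neq0$, and so $p>2^{31}$ by \cite{HHO}. Theorem \ref{HR} (\ref{HR1}) gives a congruence in $S_{n-5,5}$.

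By Tsushima's dimension formula \cite{Ts}, we have $\dim S_{j,5}\leq1$ for $j\leq22$, and this space is zero for $j\leq16$. So $S_{n-5,5}$ is a line and $\mu_2$ is an integer. The prime $p$ divides $9(1+2^{n-1})-\mu_2$. By (\ref{bound}), we have $|\mu_2|\leq15\cdot2^{(n-1)/2}$, and therefore
$$0<9(1+2^{n-1})-\mu_2<2^{30}.$$
This contradicts $p>2^{31}$, and Theorem \ref{KZ} follows.

\end{document}
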